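\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sgn}{sgn}

\title{Gromov width and diameter of Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gromov width of the unit codisk bundle of a closed Riemannian surface with infinite fundamental group is at most a universal constant times the diameter. For a hyperbolic surface of genus $g$ the width is $O(\log g)$, whereas the volume only gives $O(\sqrt g)$, and the logarithmic order is attained by random surfaces. We also obtain an exponential bound for ball packings, and a bound for the Hofer--Zehnder capacity of every connected open subset which does not carry the first homology of the base. The proof passes to large covers of the surface. Its main ingredient is a stability theorem for ECH capacities, which rests on a spectral flow estimate for the Seiberg--Witten equations whose error is independent of the volume.
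\end{abstract}
\maketitle

\section{Introduction}

Gromov's non-squeezing theorem has a Riemannian reading: the unit codisk bundle of the strip $(0,w)\times\R$ has infinite volume, but it contains no symplectic ball of capacity greater than $2w$. Irie \cite{Iri} extended this, up to a constant, to all open Riemannian manifolds, with the inner radius in place of $w$. His argument displaces the codisk bundle, which is impossible over a closed base. This paper treats closed surfaces.

Write $D^*\Sigma=\{|p|<1\}\subset T^*\Sigma$ and $B(a)=\{\pi|z|^2\le a\}\subset\C^2$. The \emph{Gromov width} $\Gr(\Omega)$ is the supremum of those $a$ for which $B(a)$ embeds symplectically in $\Omega$.

\begin{theorem}\label{t:diam}
There is a constant $C$ such that every closed connected Riemannian surface $\Sigma$ with infinite fundamental group satisfies:
\[
\Gr(D^*\Sigma)\le C\diam(\Sigma).
\]
\end{theorem}

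The constant depends on neither the metric nor the genus. The sphere and the projective plane are not covered by our argument.

The width has been computed for some very symmetric metrics; see, e.g., \cite{FRV}. Bro\'ci\'c and Cant \cite{BC} derive upper bounds for it, and for its parametric versions $\Gr(f,\Omega)$, from string topology. They point out that negative curvature is the hard case. There they bound the parametric width of the zero section when $\Sigma$ is non-orientable. For orientable surfaces of genus at least two, Beiner \cite{Bei} showed that the ECH capacities of $D^*\Sigma$ are infinite, and we know of no earlier bound other than the volume bound $\Gr(D^*\Sigma)^2\le2\pi\Area(\Sigma)$. Since $\Gr(f,\Omega)\le\Gr(\Omega)$, Theorem \ref{t:diam} also bounds every parametric width.

\subsection{Ball packings and hyperbolic examples}

Let $b(R)$ be the least area of a ball of radius $R$ in the universal cover of $\Sigma$. Symplectic balls in $D^*\Sigma$ obey the same counting bound as embedded metric balls in $\Sigma$:

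\begin{theorem}\label{t:pack}
There is a constant $C$ such that, if $\Sigma$ is as in Theorem \ref{t:diam} and $D^*\Sigma$ contains $j$ disjoint symplectic balls of capacity $a$, then:
\[
j\cdot b(a/C)\le\Area(\Sigma).
\]
\end{theorem}

For a flat torus this is the volume bound up to a constant. In negative curvature it is exponentially stronger.

\begin{corollary}\label{c:hyp}
Let $\Sigma$ be a closed orientable hyperbolic surface of genus $g$. If $D^*\Sigma$ contains $j$ disjoint balls of capacity $a$, then $j(\cosh(a/C)-1)\le2g-2$. If $\iota$ is the largest radius of an embedded metric disk in $\Sigma$, then:
\[
2\iota\le\Gr(D^*\Sigma)\le C\log(4g).
\]
For a Weil--Petersson random surface, $\Gr(D^*\Sigma)$ therefore lies between two positive constant multiples of $\log g$, with probability tending to one as $g\to\infty$.
\end{corollary}

\subsection{Hofer--Zehnder capacities}

A function $H\ge0$ on an open symplectic manifold $U$ is \emph{admissible} if it has compact support, equals its maximum on an open set, and has no non-constant orbit of period at most $1$. The supremum of $\max H$ over such functions is $c_{\mathrm{HZ}}(U)$. The interior of $B(a)$ has $c_{\mathrm{HZ}}=a$.

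\begin{theorem}\label{t:hz}
Let $\Sigma$ be as in Theorem \ref{t:diam}. For a universal constant $C$:
\begin{enumerate}
\item Theorem \ref{t:pack} holds for any $j$ disjoint connected open sets $U_i\subset D^*\Sigma$ such that $c_{\mathrm{HZ}}(U_i)\ge a$ and $\pi_1(U_i)\to\pi_1(\Sigma)$ is trivial;
\item if $U\subset D^*\Sigma$ is open and connected, and $H_1(U;\Q)\to H_1(\Sigma;\Q)$ is not surjective, then $c_{\mathrm{HZ}}(U)\le C\diam(\Sigma)$.
\end{enumerate}
\end{theorem}

Whether $c_{\mathrm{HZ}}(D^*\Sigma)$ itself is finite for an orientable hyperbolic surface is an open question \cite{ABB,BS,BC}, and we do not settle it.

\subsection{Punctured surfaces}

Let $c_k$ denote the $k$th ECH capacity. The results above are consequences of:

\begin{theorem}\label{t:punct}
There is a constant $C_0$ with the following property. Let $\Sigma$ be a closed connected oriented Riemannian surface covered by $n$ closed balls of radius $R$. Let $q\in\Sigma$ and $k\ge1$. Then each compact subset of $D^*(\Sigma\setminus\{q\})$ lies in the interior of a Liouville domain $X\subset T^*\Sigma$ with connected boundary and:
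\[
c_k(X)\le C_0R(k+n).
\]
\end{theorem}

A ball in $D^*\Sigma$ has $d$ lifts to a cover of degree $d$, and a single fiber meets only a bounded number of them. We apply Theorem \ref{t:punct} to the cover, with $k$ and $n$ of order $d$, and divide by $d$. This works because the diameter of the cover does not appear in the bound.

\subsection{Deformations of bounded geometry}

If the puncture is replaced by a long slit passing near every point, then the bound $c_k\lesssim Rk$ follows from Irie's work and an explicit embedding. The difficulty is to show that retracting the slit to a point costs its length only once, and not $k$ times. This is a case of a general theorem.

A \emph{contact coframe} on a closed connected three-manifold $Y$ is a coframe $e=(e^1,e^2,\lambda)$ with $d\lambda=2e^1\wedge e^2$. We use the metric for which $e$ is orthonormal. Call $e$ \emph{$B$-bounded} if the injectivity radius is at least $1/B$ and $|\nabla^ie|\le B$ for $i\le100$. The \emph{mass} of a smooth path of contact coframes is:
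\[
M=\int\!\!\int_Y\ \sup_{B_t(x,2)}\bigl(|\partial_te_t|+|\nabla\partial_te_t|\bigr)\,d\vol_t(x)\,dt,
\]
where balls, norms and volume are those of $e_t$. The mass does not depend on the parametrization of the path.

\begin{theorem}\label{t:stab}
For each $B$ there is a constant $C_B$ with the following property. Let $(e_t)_{t\in[0,1]}$ be a path of $B$-bounded contact coframes on $Y$ of mass $M$, whose contact structures have non-zero ECH contact invariant. If $1\le k\le\vol(Y,e_i)$ for $i=0,1$, then:
\[
c_k(Y,\lambda_0)\le C_B\bigl(c_k(Y,\lambda_1)+k+M\bigr).
\]
\end{theorem}

The constant depends on neither the topology nor the volume of $Y$. The proof uses the max-min families of monopoles of Taubes \cite{T2} and of Cristofaro-Gardiner, Hutchings and Ramos \cite{CHR}. These recover $c_k$ as a parameter $r$ tends to infinity. We show that they already determine $c_k+k$, up to a bounded factor, at a value of $r$ depending only on $B$. At that value a deformation changes the action by at most a multiple of its mass. The new input is Proposition \ref{p:sf}, a version of the spectral flow estimates of \cite{T2,CS} in which the energy of the solution replaces the volume of $Y$.

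\subsection{Conventions}

Floer groups have $\Z/2$ coefficients. As in \cite{CHR}, $c_\sigma(Y,\lambda)$ is the least action needed to represent a class $\sigma\in\mathrm{ECH}(Y,\xi,0)$, and $c_k(Y,\lambda)$ is the minimum of $c_\sigma$ over the classes with $U^k\sigma=[\emptyset]$. It is continuous in $\lambda$. For a Liouville domain, $c_k(X)=c_k(\partial X)$. These numbers are monotone under symplectic embeddings, and are at most $ka$ for an ellipsoid whose smaller area is $a$ \cite{H1}.

We write $x\lesssim y$ and $x=O(y)$ for bounds up to a constant. The constant is universal in \S\ref{s:geom} and depends only on $B$ in \S\ref{s:sf} and \S\ref{s:ech}.

\section{Slits and covering spaces}\label{s:geom}

In this section we deduce the other results from Theorem \ref{t:stab}.

\subsection{Codisk bundles of open surfaces}

Irie \cite[Theorem 2.7]{Iri} proves that, if $S$ is an open Riemannian surface of inner radius at most $R$ and $K\subset S$ is compact, then there is a smooth $f:S\to[0,L]$ with $|df|\ge1$ near $K$ and $L\lesssim R$. We turn such a function into an embedding. Overlapping sheets are separated by the lift used in symplectic folding; compare \cite{Gu}.

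\begin{lemma}\label{l:cyl}
Let $S$ be an oriented Riemannian surface, $K\subset S$ a compact set, and $f:S\to[0,L]$ a smooth function with $|df|\ge1$ near $K$. Then the closed unit codisk bundle over $K$ embeds symplectically in $\{\pi|z_1|^2<6L\}\subset\C^2$.
\end{lemma}

\begin{proof}
Put $W=\nabla f/|\nabla f|^2$, so that $Wf=1$ and $|W|\le1$ near $K$. Cover $K$ by the interiors of finitely many closed flow boxes of $W$, each bounded by two orbit segments and two level segments of $f$. Let $S'$ be their union. Call a maximal orbit segment in $S'$ a \emph{leaf}. Leaves are compact, and only finitely many of them, say $\ell_1,\dots,\ell_m$, contain a side of a box. The rest of $S'$ is a finite disjoint union of strips $I_\nu\times(0,1)$. Here $f$ is the coordinate on the closed interval $I_\nu$, the leaves are the sets $I_\nu\times\{\mathrm{pt}\}$, and each end of a strip is attached to some $\ell_i$.

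We choose three smooth functions on $S'$ which are constant on leaves. First choose $y:S'\to\R/\Z$ with $df\wedge dy>0$ which vanishes on each $\ell_i$ and goes once around the circle along each strip. To do so, take a transverse coordinate in a thin flow box around each $\ell_i$ and extend it over the strips.

Next choose $u:S'\to\R$ equal to $i$ near $\ell_i$. On the $\nu$th strip it is a function $u_\nu(y)$. If $\nu\ne\nu'$ and $I_\nu\cap I_{\nu'}\ne\emptyset$, then the two strips are not attached to the same side of the same $\ell_i$. Hence $u_\nu-u_{\nu'}$ is non-zero near $y=0$ and $y=1$. For generic $u$ these differences have finitely many zeros, and different pairs have different zeros.

Finally choose $w:S'\to[0,1]$, vanishing near the $\ell_i$, with $|w_\nu-w_{\nu'}|=1$ at each zero of each such difference $u_\nu-u_{\nu'}$.

Write a covector as $p_f\,df+p_y\,dy$. Translation by the closed form $Tu\,dy+3\,d(fw)$, followed by the cotangent lift of $(f,y)$, is the symplectic immersion:
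\[
\Phi=\Bigl(f,\ p_f+3w,\ y,\ p_y+Tu+3f\frac{dw}{dy}\Bigr).
\]
On the unit codisk bundle over $K$ we have $|p_f|=|p(W)|\le1$, and $p_y$ is bounded. The pairs $x\ne x'$ in $K$ on which $(f,y)$ agrees form a compact set. For each such pair, either $u(x)\ne u(x')$ or $|w(x)-w(x')|=1$. If $|w(x)-w(x')|>2/3$, the second component of $\Phi$ separates the two fibers. On the remaining compact set of pairs, $|u(x)-u(x')|$ is bounded below, so the last component separates the fibers once $T$ is large.

Thus $\Phi$ is an embedding into the product of $[0,L]\times[-1,4]$ with a compact annulus. The rectangle has area $5L$, and the annulus embeds in $\C$.
\end{proof}

\subsection{Proof of Theorem \ref{t:punct}}

\subsubsection{The slit}

Consider $q$ and the centers of the $n$ balls, and join two of these points if their distance is at most $2R$. The resulting graph is connected. Realize a spanning tree by paths in general position and take a subtree of their union. This gives an embedded tree through all the points, of length at most $2Rn+\epsilon$. The boundary of a thin neighborhood of the tree is a simple closed curve. Move it slightly so that it passes through $q$, and delete a short piece next to $q$. We obtain a smooth embedded arc $\gamma$ which starts at $q$, has length $\ell\le5Rn$, and passes within distance $2R$ of every point.

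Multiply all lengths by a large number $\Lambda$. This multiplies the symplectic form of the codisk bundle by $\Lambda$. For large $\Lambda$ the injectivity radius is large, and any fixed number of derivatives of the curvature are small. Moreover, Fermi coordinates $(x,y)\in[-3,\Lambda\ell+3]\times[-3,3]$ along a slight extension of $\gamma$ are embedded, and the metric in them is as close to Euclidean as we like. The constants below are therefore universal.

\subsubsection{Retracting the slit}

Fix a smooth function $\rho$ which equals $1$ on $(-\infty,1]$, vanishes on $[2,\infty)$, and has $\rho'<0$ in between. For $0\le t\le\Lambda\ell$ put:
\[
V_t=2\rho(-x)\rho(x-t)\rho(|y|),\qquad H_t=|p|^2+V_t,\qquad X_t=\{H_t\le1\},
\]
with $V_t$ extended by zero. Where $1/2\le V_t\le1$ we have $|\nabla V_t|\gtrsim1$. Hence $|p|^2+|\nabla V_t|^2\gtrsim1$ on the connected hypersurface $Y_t=\partial X_t$.

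Let $\lambda_t=\lambda_{\mathrm{can}}-\epsilon\,d(p(\nabla V_t))$, with $\epsilon$ small and universal. On $Y_t$:
\[
\lambda_t(X_{H_t})=2|p|^2+\epsilon|\nabla V_t|^2-2\epsilon\operatorname{Hess}V_t(p,p)\gtrsim1.
\]
So $(X_t,\lambda_t)$ is a Liouville domain.

The Levi-Civita connection identifies $T(T^*\Sigma)$ with the Hermitian bundle $T\Sigma\otimes\C$, which has a unit complex volume form $\Theta$ because $\Sigma$ is oriented. If $\nu$ is the unit normal of $Y_t$, then $e^1+ie^2=\Theta(\nu,\cdot)/\sqrt2$ completes $\lambda_t$ to a contact coframe. Since $|dH_t|\gtrsim1$ on $Y_t$ and the derivatives of $V_t$ are bounded, these coframes are $B$-bounded for a universal $B$.

Identify the $Y_t$ with each other by the flow of $-(\partial_tH_t)\nabla H_t/|\nabla H_t|^2$. The time derivative of the pulled-back coframe is $O(1)$ in $C^1$, and is supported over the rectangle $[t+1,t+2]\times[-2,2]$. The path therefore has mass $M\lesssim\Lambda\ell$. Also $\vol(Y_t)\ge k$ once $\Lambda$ is large.

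\subsubsection{Conclusion}

The domain $X_{\Lambda\ell}$ lies in the closed unit codisk bundle over a compact subset of $\Sigma\setminus\gamma$. This surface has inner radius at most $2\Lambda R$. By Irie's theorem and Lemma \ref{l:cyl}, $X_{\Lambda\ell}$ embeds in an ellipsoid whose smaller area is $O(\Lambda R)$. Hence $c_k(X_{\Lambda\ell})\lesssim k\Lambda R$, and Theorem \ref{t:stab} gives:
\[
c_k(X_0)\lesssim k\Lambda R+k+\Lambda Rn.
\]
Take $\Lambda\ge1/R$ and undo the rescaling. Then $X_0$ becomes a Liouville domain with $c_k\lesssim R(k+n)$. It contains the unit codisk bundle over the complement of the ball of radius $3/\Lambda$ around $q$.\hfill$\square$

\subsection{Admissible Hamiltonians and ECH capacities}

We use Hutchings's comparison theorem \cite[\S6]{H2}. Let $X$ be a Liouville domain with connected nondegenerate boundary, let $J$ be a compatible almost complex structure on its completion which is cylindrical on the end, and let $x_1,\dots,x_k\in X$ be distinct. Then there is a punctured $J$-holomorphic curve without constant components which passes through the $x_i$ and has area at most $c_k(X)$ in $X$.

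\emph{Remark.} Some sources require the identity $U^k\sigma=[\emptyset]$ to hold in filtered ECH. This makes no difference here. The comparison only uses that the cobordism map of $X$ is non-zero on $U^k\sigma$, and that map factors through unfiltered ECH.

\begin{lemma}\label{l:hz}
Let $X$ be a Liouville domain with connected boundary. If $H_1,\dots,H_k$ are admissible and have disjoint supports in the interior of $X$, then $\sum\max H_i\le c_k(X)$.
\end{lemma}

For balls one can use the monotonicity of $c_k$ instead of this lemma. Its proof stretches $J$ across a family of level sets, in the spirit of \cite{FH}.

\begin{proof}
We may perturb $\partial X$ to be nondegenerate. Let $H$ be one of the $H_i$, and let $I\subset(0,\max H)$ be a compact set of regular values of nearly full measure. Near $H^{-1}(I)$ choose a vector field $Z$ with $dH(Z)=\omega(Z,X_H)=1$. Let $\theta=\omega(Z,\cdot)$ and $\xi=\ker dH\cap\ker\theta$, and fix a compatible complex structure on $\xi$.

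We claim that, for large $\tau$, every loop $\gamma:\R/T\Z\to H^{-1}(I)$ with $\dot\gamma=X_H+v$ and $v\in\xi$ satisfies:
\begin{equation}\label{e:loop}
\int_0^T(1+\tau|v|^2)\,dt\ge1.
\end{equation}
Otherwise there is a sequence of such loops with $T\le1$ and $\int|v|^2\to0$. If $T$ stays away from $0$, a subsequence converges to a non-constant closed orbit of period at most $1$, contradicting admissibility. If $T\to0$, the loops shrink to points. In a chart, subtract from $\theta$ its value at a point of $\gamma$. This gives:
\[
T=\int_\gamma\theta\le C_H\operatorname{length}(\gamma)^2\le C_H'\Bigl(T^2+T\int|v|^2\Bigr),
\]
which is impossible. The claim follows.

Choose $J$ so that $JZ=\tau X_H$ and $J|_\xi$ is the fixed structure on $H^{-1}(I)$, for each $H_i$. Let $u$ be the curve given above through maximum points of the $H_i$. By exactness every component of $u$ has a puncture, so $H\circ u$ takes each value $h\in I$. If $h$ is a regular value of $H\circ u$, its preimage contains a circle. The form $\theta$ does not vanish on this circle, since $\xi$ is $J$-invariant. So the circle can be parametrized as in the claim.

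With $\dot\gamma=X_H+v$ we have $J\dot\gamma=-Z/\tau+Jv$. Evaluating on the pair $(\dot\gamma,J\dot\gamma)$ shows that $\omega=(1+\tau|v|^2)\,dH\wedge\theta$ on the tangent plane of $u$. By the coarea formula and \eqref{e:loop}, the area of $u$ in $H^{-1}(I)$ is at least the measure of $I$. Now sum over $i$.
\end{proof}

\subsection{Proofs of the applications}

\subsubsection{Proof of Theorem \ref{t:hz}}

For (1), choose admissible functions $H_i$ on $U_i$ with $\max H_i\ge a/2$, and put $R=a/(8C_0)$. The group $\pi_1(\Sigma)$ is infinite and residually finite. So there are oriented covers $\widehat\Sigma$ of arbitrarily large finite degree $d$ in which every loop of length at most $4R$ is contractible. Balls of radius $R$ in $\widehat\Sigma$ have area at least $b(R)$. A maximal $2R$-separated set then shows that $\widehat\Sigma$ is covered by $n\le d\Area(\Sigma)/b(R)$ closed balls of radius $2R$.

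The preimage of $U_i$ consists of $d$ copies of $U_i$, so we obtain $jd$ admissible functions with disjoint supports. Let $q\in\widehat\Sigma$ lie over a fixed point of $\Sigma$. In the universal cover only a finite number $m$ of the lifted supports meet a given fiber over that point. Hence at most $m$ of our supports meet $T^*_q\widehat\Sigma$, and $m$ is independent of $d$.

Apply Theorem \ref{t:punct} and Lemma \ref{l:hz} to $k=jd-m$ of the others:
\[
\frac{ka}2\le2C_0R(k+n)=\frac a4(k+n).
\]
Thus $jd-m\le n\le d\Area(\Sigma)/b(R)$. Dividing by $d$ and letting $d\to\infty$ proves (1).

For (2), choose a surjection $\pi_1(\Sigma)\to\Z$ which vanishes on $\pi_1(U)$, and let $H$ be admissible on $U$. In the associated cyclic cover of degree $d$ there are $d$ disjoint copies of $H$. Comparison with the infinite cyclic cover shows that at most $m$ of them meet a given fiber, with $m$ independent of $d$. If this cover is non-orientable, pull the remaining copies back to its orientation cover, where they are still admissible. The resulting surface is covered by $2d$ closed balls of radius $\diam(\Sigma)$. Hence $(d-m)\max H\le3C_0d\diam(\Sigma)$, and we let $d\to\infty$.\hfill$\square$

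\subsubsection{Proofs of Theorems \ref{t:diam} and \ref{t:pack} and of Corollary \ref{c:hyp}}

Theorem \ref{t:pack} is a case of Theorem \ref{t:hz}(1). Theorem \ref{t:diam} is a case of Theorem \ref{t:hz}(2), since $H_1(\Sigma;\Q)\ne0$.

For a hyperbolic surface, $b(R)=2\pi(\cosh R-1)$ and $\Area(\Sigma)=2\pi(2g-2)$. This gives both upper bounds in the corollary. The exponential map does not decrease lengths, so $D^*\Sigma$ contains the Lagrangian product of Euclidean disks of radii $\iota$ and $1$. Inscribing a square in each disk gives a product of two rectangles of area $2\iota$, and hence the lower bound. Finally, Mirzakhani \cite{Mir} proved that $\iota\gtrsim\log g$ with Weil--Petersson probability tending to one.\hfill$\square$

\section{Spectral flow and energy}\label{s:sf}

Throughout this section $e$ is a $B$-bounded contact coframe on $Y$, and $r\ge r_0$. The number $r_0$ depends only on $B$ and is increased finitely many times.

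\subsection{The equations}

We follow the conventions of \cite{T2,CHR}. Put $e^3=\lambda$. The coframe trivializes the spinor bundle of the canonical spin$^c$ structure, with $\cl(e^j)=i\sigma_j$ for the Pauli matrices $\sigma_j$. Let $\psi_0=(1,0)$, and let $\nabla$ be the canonical spin$^c$ connection, whose Dirac operator annihilates $\psi_0$. Its connection form is bounded in this trivialization. In particular the curvature of its determinant is $d\kappa$ for a global one-form $\kappa=O(1)$.

A \emph{configuration} is a pair $(A,\psi)$, where $A$ is an imaginary one-form and $\psi$ is a spinor. Put $\nabla_A=\nabla+A$, let $D_A$ be its Dirac operator, and let $F_A=dA$. We write $\psi=\alpha\psi_0+\beta$ with $\beta\perp\psi_0$. With $\tau(\psi)=\sum(\psi^*\cl(e^j)\psi)e^j$, the equations are:
\begin{equation}\label{e:sw}
G:=*F_A-r(\tau(\psi)-i\lambda)-i*d\mu=0,\qquad D_A\psi=0.
\end{equation}
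The generic real one-form $\mu$ is chosen after $Y$, with $\|\mu\|_{C^{100}}(1+\vol Y)$ smaller than a constant depending on $B$. The configuration $(0,\psi_0)$ is the \emph{vacuum}. It solves \eqref{e:sw} when $\mu=0$. Set:
\[
\cs(A)=-\int_YA\wedge dA,\qquad E(A)=i\int_Y\lambda\wedge F_A.
\]

We shall also use the \emph{rescaled metric}, in which lengths are multiplied by $\sqrt r$. Its geometry is bounded uniformly in $r$. A configuration is \emph{controlled} if $\psi$, $F_A$ and their covariant derivatives of order at most $50$ are $O(1)$ in the rescaled metric.

The next lemma is a three-dimensional form of the basic inequality of \cite{T1}. We need that no multiple of $\vol Y$ appears in it.

\begin{lemma}\label{l:energy}
Every solution of \eqref{e:sw} is controlled, and in the original metric:
\[
\int_Y|\nabla_A\alpha|^2+r(1-|\alpha|^2)^2+r|\beta|^2\le2(E(A)+1).
\]
\end{lemma}

\begin{proof}
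The Weitzenb\"ock formula says that $D_A^2-\nabla_A^*\nabla_A+\cl(*F_A)$ is a bounded endomorphism independent of $A$. By \eqref{e:sw}:
\begin{equation}\label{e:cl}
-\cl(*F_A)=r(2\psi\psi^*-|\psi|^2-\sigma_3)+O(|d\mu|).
\end{equation}
The maximum principle gives $|\psi|^2\le1+O(1/r)$. So $\psi$ and $F_A$ are bounded in the rescaled metric, in which the coefficients of \eqref{e:sw} are also bounded. Elliptic bootstrapping in Coulomb gauge on unit balls shows that the solution is controlled.

Write $\equiv$ for equality up to $O(\int|\nabla_A\alpha||\beta|)$ and $O(\int|d\mu|)$. Put $w=1-|\alpha|^2+|\beta|^2$. Then $iF_A(e_1,e_2)=rw+O(|d\mu|)$, so $E\equiv r\int w$. We compute the $L^2$ norm of $\phi=D_A(\alpha\psi_0)=\cl(\nabla_A\alpha)\psi_0$ in two ways.

First, with $\jmath=\operatorname{Im}(\bar\alpha\nabla_A\alpha)$ we have the pointwise identity:
\[
|\phi|^2=|\nabla_A\alpha|^2-d\jmath(e_1,e_2)-|\alpha|^2\,iF_A(e_1,e_2).
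\]
Stokes's theorem and $d\lambda=2e^1\wedge e^2$ give:
\[
\int d\jmath(e_1,e_2)=2\int\jmath(e_3)=-2\operatorname{Re}\langle\phi,\alpha\psi_0\rangle_{L^2}.
\]
Since $\phi=-D_A\beta$, we have $\langle\phi,\alpha\psi_0\rangle=-\langle\beta,\phi\rangle\equiv0$. Therefore:
\[
\|\phi\|^2\equiv\|\nabla_A\alpha\|^2-r\int|\alpha|^2w.
\]

Second, $\|\phi\|^2=-\langle D_A^2(\alpha\psi_0),\beta\rangle$. Because $D_0\psi_0=0$:
\[
D_A^2(\alpha\psi_0)=(\nabla_A^*\nabla_A\alpha)\psi_0-2\sum_j(\nabla_A\alpha)(e_j)\nabla_{e_j}\psi_0-\alpha\cl(*F_A)\psi_0.
\]
With \eqref{e:cl} this gives $\|\phi\|^2\equiv-2r\int|\alpha|^2|\beta|^2$.

Compare the two expressions and add $E\equiv r\int w$:
\[
\|\nabla_A\alpha\|^2+r\int\bigl((1-|\alpha|^2)^2+|\beta|^2+|\alpha|^2|\beta|^2\bigr)\equiv E.
\]
For large $r_0$ the first error term is at most half of the left side. The second is at most $1$ by the choice of $\mu$.
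\end{proof}

\subsection{The spectral flow estimate}

For the rest of this section we use the rescaled metric. The linearization of \eqref{e:sw} with gauge fixing is a real self-adjoint operator:
\[
L_{A,\psi}=L^0_A+P_\psi\quad\text{on}\quad(iT^*Y\oplus i\R)\oplus\C^2;
\]
see \cite[\S3]{T2}. Here $L_A^0(b,f,\eta)=(*db-df,\,-d^*b,\,D_A\eta)$. The endomorphism $P_\psi$ is the sum of the map $(b,f)\mapsto\sqrt2(\cl(b)+f)\psi$ and its adjoint.

Since $|(\cl(b)+f)\psi|^2=(|b|^2+|f|^2)|\psi|^2$, we have $P_\psi^2=2|\psi|^2$. The rule $\cl(v)\cl(b)=-v\cdot b-\cl(*(v\wedge b))$ shows that $P_\psi$ anticommutes with the symbol of $L_A^0$. Hence, for a universal constant $C_1$:
\begin{equation}\label{e:boch}
\|L_{A,\psi}z\|^2\ge\int_Y\bigl(2|\psi|^2-C_1|\nabla_A\psi|\bigr)|z|^2.
\end{equation}
As $|\nabla\psi_0|=O(r^{-1/2})$, the vacuum operator has no spectrum in $(-1,1)$.

Let $\gr(A,\psi)$ be the spectral flow grading of \cite[\S2.2]{CHR}, normalized to vanish at the vacuum. If $L_{A,\psi}$ has a kernel, its zero eigenvalues may be counted with either sign.

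\begin{proposition}\label{p:sf}
Every solution of \eqref{e:sw}, reducible or not, satisfies:
\[
\Bigl|\gr(A,\psi)+\frac{\cs(A)}{4\pi^2}\Bigr|\lesssim\sqrt r\,(E(A)+2).
\]
\end{proposition}

Fix a solution and put $N=\sqrt r(E(A)+2)\ge1$. In the rescaled metric, Lemma \ref{l:energy} reads:
\begin{equation}\label{e:N}
\int_Y|\nabla_A\alpha|^2+(1-|\alpha|^2)^2+|\beta|^2\le2N.
\end{equation}
Call a set \emph{sparse} if it is covered by $O(N)$ unit balls. The unit neighborhood of a sparse set is sparse. The solution is close to the vacuum outside a sparse set, and we shall see that only this set contributes to the error in the index formula.

\subsection{Locality of traces}

We write $\|\cdot\|_1$ for the trace norm.

\begin{lemma}\label{l:trace}
Let $(A,\psi)$ be a controlled configuration and $Z$ a closed sparse set. For $s\in[0,1]$ put $T=L_A^0+sP_\psi$ and $T_0=L_0^0+sP_{\psi_0}$.
\begin{enumerate}
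\item For each Borel function $h$, $\|1_Zh(T)\|_1\lesssim N\sup_x(1+x^2)^2|h(x)|$.
\item If $2|\psi|^2-C_1|\nabla_A\psi|\ge1$ outside $Z$, then $L_{A,\psi}$ has $O(N)$ eigenvalues in $[-1/2,1/2]$.
\item If $(A,\psi)=(-u^{-1}du,u\psi_0)$ outside $Z$ for a smooth $u:Y\setminus Z\to S^1$, then each Schwartz function $h$ satisfies:
\[
|\Tr h(T)-\Tr h(T_0)|+|\Tr P_\psi h(T)-\Tr P_{\psi_0}h(T_0)|\lesssim N,
\]
with a constant which also depends on $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be a unit ball. By elliptic regularity, $h(T)$ maps $L^2(Y)$ to $H^4(Q)$ with norm $O(\sup(1+x^2)^2|h|)$. In dimension three the inclusion $H^4(Q)\to L^2(Q)$ has bounded trace norm. Summing over the balls which cover $Z$ proves (1).

For (2), let $z_i$ be orthonormal eigenvectors with eigenvalues in $[-1/2,1/2]$. By \eqref{e:boch}, $\|1_Zz_i\|^2\gtrsim1$. By (1), applied to the indicator function of the interval, $\sum\|1_Zz_i\|^2\lesssim N$.

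For (3), choose a cutoff $\chi$ with bounded derivatives which vanishes near $Z$ and equals $1$ outside the unit neighborhood of $Z$. Let $S$ multiply forms by $\chi$ and spinors by $\chi u$. Then $P_\psi S=SP_{\psi_0}$, and $K=TS-ST_0$ is a bounded endomorphism with sparse support. If $g(x)=\int\hat g(t)e^{itx}dt$, then, after complexifying:
\[
g(T)S-Sg(T_0)=i\int_\R\hat g(t)\int_0^te^{it'T}Ke^{i(t-t')T_0}\,dt'\,dt.
\]
Write $h=h_1h_2$ with $h_2=(1+x^2)^{-2}$. Both factors satisfy $\int|t\hat h_j|<\infty$, and:
\begin{align*}
h(T)S-Sh(T_0)={}&h_1(T)\bigl(h_2(T)S-Sh_2(T_0)\bigr)\\
&+\bigl(h_1(T)S-Sh_1(T_0)\bigr)h_2(T_0).
\end{align*}
By (1), $h_1(T)K$ and $Kh_2(T_0)$ have trace norm $O(N)$. So the same holds for $h(T)S-Sh(T_0)$. Now $SS^*=S^*S=\chi^2$, and $1-\chi^2$ has sparse support. Modulo $O(N)$ we therefore have:
\begin{align*}
\Tr P_\psi h(T)&=\Tr P_\psi h(T)SS^*\\
&=\Tr SP_{\psi_0}h(T_0)S^*=\Tr P_{\psi_0}h(T_0).
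\end{align*}
The same computation works without the factors $P$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sf}}

\subsubsection{Reduction to an exact vacuum}

For a small fixed $\delta$, let:
\[
Z_0=\bigl\{|1-|\alpha|^2|+|\beta|+|\nabla_A\alpha|+|\nabla_A\beta|\ge\delta\bigr\}.
\]
The solution is controlled, so the integral in \eqref{e:N} is bounded below on each ball of radius $1/2$ centered in $Z_0$. (For the last term, a lower bound on $|\nabla_A\beta|$ and an upper bound on $|\nabla_A^2\beta|$ force $|\beta|$ to be bounded below at a nearby point.) A maximal $1$-separated subset of $Z_0$ thus has $O(N)$ points, and $Z_0$ is sparse.

Outside $Z_0$ put $u=\alpha/|\alpha|$ and $b=-u^{-1}du-A$, so that $|b|\lesssim|\nabla_A\alpha|$. Let $Z$ be the closed unit neighborhood of $Z_0$. Choose a cutoff $\chi$ with bounded derivatives which vanishes near $Z_0$ and equals $1$ outside $Z$. For $s\in[0,1]$ define:
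\[
(A_s,\psi_s')=\bigl(A+s\chi b,\ \psi+s\chi(u\psi_0-\psi)\bigr).
\]
These configurations are controlled. If $\delta$ is small and $r_0$ is large, they satisfy the hypothesis of Lemma \ref{l:trace}(2). In particular the kernels of their operators have dimension $O(N)$, so the convention for zero eigenvalues is immaterial.

The $s$-derivative of the operator is bounded. Divide $[0,1]$ into $O(1)$ intervals on which the operator changes by at most $1/4$. On each of these only eigenvalues which start in $[-1/2,1/2]$ can cross zero. So $\gr$ changes by $O(N)$ along the path.

The change in $\cs$ is $-\int\chi b\wedge(F_A+F_{A_1})$. The form $F_{A_1}$ is bounded and supported in $Z$, and $|F_A|\lesssim|1-|\alpha|^2|+|\beta|+|d\mu|$. By \eqref{e:N} and Cauchy--Schwarz, this change is also $O(N)$.

It is therefore enough to prove the estimate, with the same $N$, for a controlled configuration $c=(A,\psi)$ as in Lemma \ref{l:trace}(3). Denote the vacuum by $c_0$.

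\subsubsection{The index formula}

For a self-adjoint elliptic operator $T$ put $\zeta(T)=\Tr(\sgn-\erf)(T)$, with $\sgn0=1$. Summing over eigenvalues shows that the spectral flow of a path $T_s$ equals:
\begin{equation}\label{e:sf}
\frac12\Bigl(\zeta(T_1)-\zeta(T_0)+\int_0^1\Tr\dot T_s\erf'(T_s)\,ds\Bigr).
\end{equation}
Join $c_0$ to $c$ by three straight segments, passing through $(0,0)$ and $(A,0)$. On the first and last segments we use \eqref{e:sf}, and write:
\[
I(c)=\int_0^1\Tr P_\psi\erf'(L_A^0+sP_\psi)\,ds.
\]

On the middle segment only the complex Dirac operator varies. Let $k_A(t,x)$ be the pointwise trace of the kernel of $D_Ae^{-tD_A^2}$ on the diagonal. Splitting the heat integral for the eta invariant at $t=1$ gives:
\[
\eta(D_A)+\dim_\C\ker D_A=\zeta(D_A)+\vartheta(A),\quad
\vartheta(A)=\int_0^1\!\!\int_Y\frac{k_A(t,x)}{\sqrt{\pi t}}\,dx\,dt.
\]
By the Atiyah--Patodi--Singer theorem \cite{APS}, the real spectral flow along the middle segment is the change in this quantity plus the term:
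\[
\Gamma=\pm\frac1{4\pi^2}\int_YA\wedge(dA+d\kappa).
\]
The sign is universal. In the conventions of \cite{CHR}, the quadratic part of $\Gamma$ contributes $-\cs(A)/4\pi^2$ to $\gr$; compare \cite[Proposition 5.1]{T2}.

The difference $\zeta(L_A^0)-2\zeta(D_A)$ does not depend on $A$. Hence the terms $\zeta(D_A)$ and $\zeta(D_0)$ cancel when the three segments are added, and the total spectral flow is:
\begin{equation}\label{e:total}
\Gamma+\tfrac12\bigl(\zeta(L_c)-\zeta(L_{c_0})\bigr)+\tfrac12\bigl(I(c)-I(c_0)\bigr)+\vartheta(A)-\vartheta(0).
\end{equation}

\subsubsection{The error terms}

First, $\int A\wedge d\kappa=\int F_A\wedge\kappa=O(N)$, since $F_A$ is bounded and supported in $Z$. Second, $I(c)-I(c_0)=O(N)$ by Lemma \ref{l:trace}(3). Third, $\sgn-\erf$ is the sum of a Schwartz function and a bounded function supported in $[-1/2,1/2]$. So $\zeta(L_c)-\zeta(L_{c_0})=O(N)$ by parts (2) and (3) of the lemma.

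For the last term we use the theorem of Bismut and Freed \cite{BF}: in the small-time expansion of $k_A(t,x)$, all terms of order lower than $t^{1/2}$ vanish pointwise. The remainder in this expansion is uniformly bounded for bounded geometry and controlled $A$. Thus $|k_A|+|k_0|\lesssim\sqrt t$ for $t\le1$.

The operators $D_A$ and $D_0$ are gauge equivalent outside $Z$. At a point at distance $\varrho\ge1$ from $Z$, finite propagation speed \cite{CGT} therefore gives $|k_A-k_0|\lesssim e^{-\varrho^2/(Ct)}$ for $t\le1$. The $\varrho$-neighborhood of $Z$ has volume $O(Ne^{C\varrho})$. Integrating, we find $\vartheta(A)-\vartheta(0)=O(N)$. The proposition now follows from \eqref{e:total}.\hfill$\square$

\section{From spectral flow to ECH capacities}\label{s:ech}

We return to the original metric and prove Theorem \ref{t:stab}.

\subsection{Max-min families}

The solutions of \eqref{e:sw} are the critical points of the gauge-invariant functional:
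\[
\F(A,\psi)=\tfrac12\bigl(\cs(A)-rE(A)\bigr)+i\int_YF_A\wedge\mu+r\int_Y\langle D_A\psi,\psi\rangle.
\]
Its $L^2$ gradient is $(G,2rD_A\psi)$. Suppose that $\lambda$ is nondegenerate and that the metric on $\ker\lambda$ and the form $\mu$ are generic. We use the following facts.

\begin{enumerate}
\item For $r$ outside a discrete set, the complex computing $\widehat{HM}{}^*(Y,\mathfrak s_\xi)$ is generated by the finitely many irreducible solutions and by generators associated with the reducible ones. A generator associated with $(A,0)$ has grading at most $\gr(A,0)$ \cite[\S\S2.1--2.2]{CHR}.
\item There is an isomorphism $\mathrm{ECH}_*(Y,\xi,0)\cong\widehat{HM}{}^{-*}(Y,\mathfrak s_\xi)$ which respects $U$ and sends $[\emptyset]$ to the contact invariant \cite{T3}. For large $r$ the empty set corresponds to a small perturbation of the vacuum, which has the grading of the vacuum; see \cite[Proposition 2.8]{T2} and \cite{CG}. So a homogeneous class with $U^k\sigma=[\emptyset]\ne0$ has grading $-2k$.
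\item Let $\sigma\ne0$ have grading $-2k$, and suppose that all reducible generators have grading less than $-2k$ for $r\ge r_0$. Let $\F_\sigma(r)$ be the maximum, over cocycles representing $\sigma$, of the least value of $\F$ on a generator in the cocycle. It extends to a continuous piecewise smooth function of $r>r_0$. Outside a discrete set it is the action of a solution of grading $-2k$, whose energy $E_\sigma(r)$ satisfies:
\[
\F_\sigma'(r)=-\tfrac12E_\sigma(r),\qquad\lim_{r\to\infty}E_\sigma(r)=2\pi c_\sigma(Y,\lambda).
\]
This is \cite[Lemma 2.5 and Proposition 2.6]{CHR}.
\end{enumerate}

\begin{lemma}\label{l:ode}
Suppose that $1\le k\le2\vol Y$ and that $\sigma\ne0$ has grading $-2k$. Then (3) applies, and the function $u(r)=k+2-2\F_\sigma(r)/r$ satisfies:
\[
\frac12\le\frac{u(r)}{2\pi c_\sigma(Y,\lambda)+k+2}\le2\qquad\text{for all }r>r_0.
\]
\end{lemma}

\begin{proof}
A reducible solution has $A=-\frac i2(r\lambda-2\mu)$ up to a closed form. So $E=r\vol Y+O(1)$ and $\cs=\frac12r^2\vol Y+O(r)$. Since $\vol Y\gtrsim1$, Proposition \ref{p:sf} gives:
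\[
\gr(A,0)\le\Bigl(-\frac{r^2}{8\pi^2}+O(r^{3/2})\Bigr)\vol Y<-2k
\]
for $r\ge r_0$. Thus (3) applies.

Let $(A,\psi)$ be the solution given there, and put $y=E_\sigma+k+2>0$. Then:
\[
u-y=-\frac1r\Bigl(\cs(A)+2i\int F_A\wedge\mu\Bigr),\qquad u'=\frac{y-u}r.
\]
Proposition \ref{p:sf} gives $|\cs(A)|\lesssim\sqrt r\,y$. By Lemma \ref{l:energy}, $\|F_A\|_{L^2}^2\lesssim ry$, so the term with $\mu$ obeys the same bound. Hence $|u-y|\lesssim r^{-1/2}y$. For large $r_0$ it follows that $u>0$ and $|u'|\lesssim r^{-3/2}u$. The total variation of $\log u$ on $(r_0,\infty)$ is then at most $\log2$. Finally, $u(r)\to2\pi c_\sigma+k+2$ as $r\to\infty$.
\end{proof}

\subsection{Continuation at a fixed parameter}

Let $(e_t)$ be a path of $B$-bounded coframes of mass $M$ whose endpoints satisfy the hypotheses of Lemma \ref{l:ode}. The product cobordism identifies the Floer groups of the two endpoints. This identification respects $U$. It also respects the contact invariant, since the contact structures are isotopic. Fix $r\in(r_0,r_0+1)$ such that both complexes are defined. Constants may now depend on $r$.

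\begin{lemma}\label{l:cont}
Let $\sigma$ be a homogeneous class with $U^k\sigma=[\emptyset]\ne0$. Its max-min values at the two endpoints satisfy $\F^0_\sigma(r)\ge\F^1_\sigma(r)-O(M+1)$.
\end{lemma}

\begin{proof}
Reparametrize the path by $s\in\R$, so that it equals $e_0$ for $s\ll0$ and $e_1$ for $s\gg0$. Interpolate between the two forms $\mu$ on a unit interval where the coframe is constant. By moving slowly, we arrange that:
\[
m:=|\partial_se|+|\nabla\partial_se|+|\partial_s\mu|\le1
\]
and that the metric $ds^2+g_s$ has bounded curvature.

The perturbation in \eqref{e:sw} is exact, with a primitive built from $r\lambda$, $\mu$ and $\kappa$. Perturb the equations on $\R\times Y$ by the four-dimensional differential of this primitive. In temporal gauge, with spinors trivialized by $e_s$, they take the form:
\begin{equation}\label{e:flow}
\partial_sA=-G+a,\qquad\partial_s\psi=-D_A\psi+b\psi,\qquad|a|+|b|\lesssim m.
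\end{equation}
The one-form $a$ and the endomorphism $b$ come from the $s$-derivatives of the primitive and of the metric. Consider a solution which converges to solutions of \eqref{e:sw} at both ends. The four-dimensional Weitzenb\"ock formula and the maximum principle give $|\psi|\lesssim1$. On each slice we then have $|F_A|\lesssim1+|G|$.

Let $\F_s$ be the functional at time $s$. The term $\cs$ does not involve $s$, and the partial $s$-derivative of the other terms is $O(\int m(1+|F_A|+|\nabla_A\psi|))$. Together with \eqref{e:flow} this gives:
\begin{equation}\label{e:action}
\frac d{ds}\F_s\le-\|G\|^2-2r\|D_A\psi\|^2+C\int_Ym\,(1+|G|+|\nabla_A\psi|).
\end{equation}

Cover the slice by unit balls $Q_j$ whose doubles have bounded overlap. Put:
\[
m_j=\sup_{Q_j}m,\qquad z_j^2=\int_{2Q_j}|G|^2+|D_A\psi|^2.
\]
The Weitzenb\"ock formula with a cutoff gives:
\[
\int_{Q_j}|\nabla_A\psi|^2\lesssim\int_{2Q_j}\bigl(|D_A\psi|^2+|F_A|+1\bigr)\lesssim1+z_j^2.
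\]
So the last term of \eqref{e:action} is $O(\sum m_j(1+z_j))$. As $m_j\le1$, we have $m_jz_j\le\epsilon z_j^2+m_j/\epsilon$. For small $\epsilon$ the terms $\epsilon z_j^2$ are absorbed by the negative terms of \eqref{e:action}. Thus $d\F_s/ds\le C\sum m_j$.

Each $Q_j$ has volume bounded below and lies in $B(x,2)$ for every $x\in Q_j$. Hence $\int\sum m_j\,ds\lesssim M+1$, where the $1$ accounts for $\mu$. The action therefore increases by $O(M+1)$ at most from the negative end to the positive end. The same holds for broken solutions, because their other pieces are downward gradient lines.

Take a cocycle for $e_1$ which represents $\sigma$ and whose generators have action at least $\F_\sigma^1(r)$. Its image under the cobordism map represents $\sigma$ for $e_0$. This map is defined using an auxiliary perturbation. Let the perturbation tend to zero, along a sequence for which the image cocycle is constant; this is possible since there are finitely many generators of grading $-2k$. By compactness, each generator of the image is the negative end of a broken solution of \eqref{e:flow} whose positive end lies in the original cocycle; see \cite[\S\S24--25]{KM} and \cite{HT}. So each of these generators has action at least $\F_\sigma^1(r)-O(M+1)$.
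\end{proof}

\subsection{Proof of Theorem \ref{t:stab}}

We may assume that $c_k(Y,\lambda_1)$ is finite. An arbitrarily small perturbation makes the endpoints nondegenerate and generic. It changes $B$, $M$ and the two capacities by at most $1$, and keeps $k\le2\vol Y$ at both ends.

Choose $\sigma$ with $U^k\sigma=[\emptyset]$ and $c_\sigma(Y,\lambda_1)=c_k(Y,\lambda_1)$. Passing to its component of grading $-2k$, we may assume that it is homogeneous. Let $u_0$ and $u_1$ be the functions of Lemma \ref{l:ode} for the two endpoints. At the value of $r$ fixed above, Lemmas \ref{l:ode} and \ref{l:cont} give:
\begin{align*}
2\pi c_k(Y,\lambda_0)&\le2\pi c_\sigma(Y,\lambda_0)\le2u_0(r)\le2u_1(r)+O(M+1)\\
&\le4\bigl(2\pi c_k(Y,\lambda_1)+k+2\bigr)+O(M+1).
\end{align*}
Since $k\ge1$, this is the required inequality.\hfill$\square$

\end{document}
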